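# Quantum multi-prover proofs with limited entanglement: from NEXP to EXPSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kobayashi and Matsumoto proved that quantum multi-prover interactive proofs lie in NEXP if the provers share polynomially many qubits and do not communicate. We remove the second hypothesis and determine the resulting class: with unlimited classical communication it is exactly EXPSPACE. This answers a question of Ben-Or, Hassidim and Pilpel from 2008. We also show that the NEXP bound survives polynomially many classical messages of unbounded length. For non-communicating provers, it survives shared states of unbounded dimension whose relative entropy of entanglement is polynomial.

## 1. Introduction

### The model

A polynomial-time quantum verifier interacts with $k$ provers for $m$ rounds. In each round he sends every prover a register of dimension $d\ge2$ and gets it back. The number of qubits exchanged, $Q=2km\log_2d$, is polynomial in the input length $n$. The provers have finite-dimensional memories of any size. They have *limited entanglement* if their initial shared state has at most a fixed polynomial number of qubits.

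*Communicating* (LOCC) provers may also make *broadcasts* during each round. In a broadcast, one prover, determined by the earlier broadcasts, applies an instrument with finitely many outcomes and tells the other provers the outcome. A strategy is a finite tree, with no bound on its size. The *value* is the supremum of the acceptance probability.

Resource bounds apply to honest and dishonest provers alike. Completeness is $1$ and soundness is $1/2$ unless stated otherwise.

### Previous results

Kobayashi and Matsumoto [KM] proved the NEXP upper bound for non-communicating provers with limited entanglement. It is still the bound used for this regime; see [DM]. Some restriction on entanglement is necessary, since $\mathrm{MIP}^*=\mathrm{RE}$ [JNVWY]. Dong et al. [DFNQXY] proved an incomparable NEXP bound for noisy maximally entangled states, classical messages and constant-length answers.

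Ben-Or, Hassidim and Pilpel [BHP] introduced communicating unentangled provers and gave a two-round protocol for NEXP. They asked for the correct upper bound, whether more provers or rounds help, and what happens with a single round or with bounded entanglement. To my knowledge, NEXP has remained the best lower bound (see the discussion in [AHL]), and no upper bound better than the trivial RE was known.

### New results

For a shared state $\rho$, let $E_R(\rho)=\min_\sigma D(\rho\|\sigma)$, where $\sigma$ ranges over fully separable states and relative entropy is measured in nats.

**Theorem 1.** Quantum multi-prover interactive proofs recognize exactly NEXP in each of the following models.

* (a) The provers have limited entanglement and make polynomially many broadcasts, each of unbounded length.
* (b) The provers do not communicate and share a state of arbitrary dimension with polynomially bounded $E_R$.

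Each upper bound contains the theorem of [KM]. Part (b) cannot be obtained by approximating the shared state. There are states on $\mathbb C^h\otimes\mathbb C^h$ with $E_R=O(\log\log h)$ and nearly maximal entanglement of formation [HLW].

**Theorem 2 (main result).** With limited entanglement and unlimited classical communication, quantum multi-prover interactive proofs recognize exactly EXPSPACE. Moreover, every language in EXPSPACE has a one-round protocol with two unentangled communicating provers, completeness $1$, and constant soundness less than $1$.

The lower bounds hold for every fixed polynomial entanglement bound, including zero. The upper bounds in Theorems 1(a) and 2 hold even for efficiently computable thresholds with gap $2^{-\mathrm{poly}(n)}$. The EXPSPACE upper bound rests on the following result.

**Theorem 3.** For every verifier and every $0<\varepsilon<1$, unentangled communicating provers can come within $\varepsilon$ of their value using $(2^Q/\varepsilon)^{O(1)}$ broadcasts.

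## 2. Upper bounds for communicating provers

It suffices to consider pure initial states. Such a state can be regarded as part of the verifier's first message, at the cost of enlarging $d$. So in §2.1 and §2.2 the provers start unentangled and the verifier is arbitrary. Put $D=d^{2m}$.

### 2.1 A game on density matrices

Replace each message sent to prover $i$ by half of a maximally entangled pair. Collect the other halves, and the registers that prover $i$ returns, in a system $R_i$.

The verifier can supply his true messages by teleportation, postselecting on the outcome that needs no correction. Each postselection succeeds with probability $d^{-2}$. His operations now commute with all later operations of the provers, so they can be postponed to the end. Hence there is an operator $0\le W\le I$, depending only on the verifier, such that
$$\Pr[\text{accept}]=2^Q\operatorname{tr}(W\rho_{R_1\cdots R_k}).$$

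Let each prover keep the environment of his operations. Conditioned on the broadcasts, the global state is then a product of $k$ pure states, one for each prover together with his $R_i$. Call the tuple $x=(\rho_1,\dots,\rho_k)$ of marginals on the $R_i$ the *position*.

In round $j$ the position lies in $K_j$, the product of $k$ copies of the set of density matrices of dimension $d^{2j-1}$. It starts at $(I/d,\dots,I/d)$ and changes by two kinds of move.

* **Split** (a broadcast). One $\rho_i$ is replaced by a finitely supported random state with mean $\rho_i$.
* **Advance** (the end of a round). Every $\rho_i$ is replaced by $\sigma_i\otimes I/d$, where $\sigma_i$ extends $\rho_i$ to the returned register.

After $m$ advances, the *payoff* on $K_{m+1}$ is $\operatorname{tr}((W\otimes I)\bigotimes_i\rho_i)\in[0,1]$.

**Lemma 4.** Suppose a finite strategy in this game has expected payoff $p$ and at most $r$ splits on each path. Then the provers can be accepted with probability $2^Qp$ using private dimension $D$ and at most $r$ broadcasts. Each broadcast has at most $D^2+1$ outcomes and one Kraus operator per outcome.

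*Proof.* As in [CLMOW], work upward from the leaves and apply Carathéodory's theorem at each split to the pairs (new state, expected payoff). This keeps at most $D^2+1$ children and preserves both means.

Prover $i$ maintains a purification of $\rho_i$. By [HJW], he can realize any split by a measurement on the purifying system. Any extension $\sigma_i$ has dimension at most $D$, so it has a purification in his private register. That state also purifies $\rho_i$, so he can reach it by a unitary. ∎

### 2.2 Bounding the number of broadcasts

Games of this kind are governed by separately concave functions [AH]. Braverman and Schneider [BS] studied the analogous convergence question for information complexity. We charge a small price for each split and then smooth the resulting value function, in the spirit of [Kry].

Let $K$ be a product of $k$ copies of the set of density matrices of dimension $h\le D$. Its center is $o=(I/h,\dots,I/h)$. Fix $0<\theta<1$ and put $Sx=(1-\theta)x+\theta o$. Call $u$ *$c$-concave* if
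$$\lambda u(x)+(1-\lambda)u(x')\le u(\lambda x+(1-\lambda)x')+c$$
whenever $\lambda\in[0,1]$ and $x,x'$ differ in only one factor. *Separately concave* means $0$-concave.

**Lemma 5.** There is an absolute constant $c_0>0$ such that the following holds with $c=c_0\theta^9/D^{18}$. For every Borel $c$-concave $u:K\to[0,1]$ there is a separately concave $w$ with
$$u(x)\le w(x)\le u(Sx)+4k\theta\qquad(x\in K).$$

*Proof.* Use Hilbert–Schmidt orthonormal coordinates on the traceless Hermitian matrices. There are fewer than $D^2$ coordinates per factor. Let $\xi$ have independent coordinates, each distributed as $\theta/(2D^2)$ times a fixed symmetric variable with a smooth density supported in $[-1,1]$. Then $\|\xi_i\|_2\le\theta/(2D)$ in every factor. Any traceless perturbation of $Sx$ by at most $\theta/D$ per factor stays in $K$.

Extend $u$ by zero outside $K$ and put $\tilde u(x)=\mathbb E\,u(Sx+\xi)$. This function is smooth. A unit vector $v$ in one factor has coordinate $\ell_1$-norm at most $D$. Differentiating the density of $\xi$ therefore gives
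$$|\partial_v^3\tilde u|\le B:=C_0D^9/\theta^3$$
for an absolute constant $C_0\ge2$.

Set $s=\theta/B\le\theta/(2D)$ and $c=\theta s^2/2$. This $c$ has the stated form, and $c\le\theta$. For $x\in K$ the points $S(x\pm sv)+\xi$ lie in $K$, so
$$\tilde u(x+sv)+\tilde u(x-sv)-2\tilde u(x)\le2c.$$
Taylor's theorem gives $\partial_v^2\tilde u(x)\le2c/s^2+Bs/3\le2\theta$. Hence
$$w(x)=\tilde u(x)+\theta\sum_i\bigl(1-\|\rho_i\|_2^2\bigr)+2k\theta$$
is separately concave.

For the lower bound, write $Sx+\xi=(1-\theta)x+\theta(o+\xi/\theta)$, where $o+\xi/\theta\in K$. Pass from $x$ to this point one factor at a time. Each change lowers $u$ by at most $\theta+c$. Thus $\tilde u\ge u-2k\theta$, and $w\ge u$.

For the upper bound, average over the symmetric variables $\xi_i$ one at a time, using $c$-concavity with $\lambda=1/2$. This gives $\tilde u(x)\le u(Sx)+kc$. ∎

*Proof of Theorem 3.* For $x\in K_j$, let $V_j(x)$ be the supremum of the expected payoff from $x$. With $c$ as in Lemma 5, let $u_j(x)$ be the supremum of
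$$\mathbb E[\text{payoff}-c\cdot\text{number of splits}].$$
The function $u_j$ takes values in $[0,1]$ and is $c$-concave. Also $u_j(x)\ge u_{j+1}(y)$ whenever $x\to y$ is an advance.

It is also Borel. Strategies of a fixed tree shape form a compact set, so their optimum is upper semicontinuous in $x$, and there are countably many shapes.

Define $S$ on each $K_j$ using its own center. If $x\to y$ is an advance, so is $Sx\to Sy$. We claim that
$$V_j(x)\le u_j(S^{m+1-j}x)+4k\theta(m+1-j).\tag{1}$$
This is clear for $j=m+1$. Assume it for $j+1$, put $a=m-j$, and let $w_j$ be given by Lemma 5 for $u_j$. For any advance $x\to y$,
$$V_{j+1}(y)\le u_j(S^ax)+4k\theta a\le w_j(S^ax)+4k\theta a.$$
The right side is separately concave in $x$, so its expectation cannot increase under splits. It therefore bounds $V_j(x)$. The upper bound on $w_j$ now gives (1).

The initial position $o$ is fixed by $S$, so $u_1(o)\ge V_1(o)-4km\theta$. Choose a strategy whose penalized payoff is at least $u_1(o)-\theta\ge-\theta$. Its expected number of splits is at most $2/c$. Stop splitting after $r=\lceil2/(c\theta)\rceil$ splits. By Markov's inequality this loses at most $\theta$, leaving payoff at least $V_1(o)-6km\theta$.

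Take $\theta=\varepsilon/(6km2^Q)$ and apply Lemma 4. Since $k,m,D\le2^Q$, we have $r=(2^Q/\varepsilon)^{O(1)}$. ∎

### 2.3 The algorithms

By Lemma 4, a strategy with $r$ broadcasts is described by the initial state and a tree of depth at most $r+m$ and branching at most $D^2+1$. Its nodes carry isometries of size $2^{\mathrm{poly}(n)}$: a column of Kraus operators at a broadcast, and $k$ local unitaries at the end of a round.

Replace these isometries and the initial state by dyadic matrices $A$ of polynomial bit precision with $\|A^\dagger A-I\|_2\le\delta$, where $\delta=2^{-\mathrm{poly}(n)}$. Every isometry is within $\delta$ of such a matrix, and conversely. Approximate the verifier's unitaries likewise.

Each level of the tree is one isometry controlled by the earlier broadcasts. The replacement therefore changes the acceptance probability by $O(k(r+m)\delta)$. If $r\le2^{\mathrm{poly}(n)}$, we can choose $\delta$ to make this less than a third of the gap.

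If $r$ is polynomial, the whole tree has size $2^{\mathrm{poly}(n)}$. Guessing and evaluating it proves the upper bound in Theorem 1(a).

In general, Theorem 3 lets us take $r=2^{\mathrm{poly}(n)}$. Enumerate the initial states and compute the optimum by depth-first recursion on the unnormalized state vector. At each node, maximize over the discretized moves and sum over their outcomes. The depth is $2^{\mathrm{poly}(n)}$, and with exact arithmetic each stack frame has $2^{\mathrm{poly}(n)}$ bits. This proves the upper bound in Theorem 2.

## 3. Bounded relative entropy of entanglement

The next argument adapts the tradeoff between overlap and Schmidt rank used for approximate ground space projectors [ALV].

**Lemma 6.** Suppose non-communicating provers are accepted with probability $p$ using a state $\rho$ with $E_R(\rho)\le E$. Let $0<\varepsilon<1$ and $s=\lceil(E+1)/\varepsilon^2\rceil$. Then they are accepted with probability at least $p-\varepsilon$ using a pure state whose local ranks are at most $(D^2+1)^s$.

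*Proof.* Fix the provers' operations, dilated to isometries. Acceptance is then an operator $0\le G\le I$ on their initial space.

Expand all messages in the standard basis. Each of the $D$ message histories $\alpha$ of prover $i$ determines an operator $K_{i,\alpha}$ on his memory. The operator $G$ is a linear combination of the products $\bigotimes_iK_{i,\alpha_i}^\dagger K_{i,\alpha_i'}$. Put $M=I+\varepsilon G$. Then $M^s$ maps any product vector to a vector with local ranks at most $(D^2+1)^s$.

Choose a separable $\sigma$ with $D(\rho\|\sigma)\le E$, and measure both states in an eigenbasis of $G$. Data processing and the Gibbs variational inequality give
$$\ln\operatorname{tr}(\sigma M^{2s})\ge2s\operatorname{tr}(\rho\ln M)-E\ge2s(\varepsilon p-\varepsilon^2/2)-E\ge2s(\varepsilon p-\varepsilon^2).$$
So some product unit vector $\phi$ has $\langle\phi|M^{2s}|\phi\rangle\ge e^{2s(\varepsilon p-\varepsilon^2)}$. For $\psi=M^s\phi/\|M^s\phi\|$, Jensen's inequality gives
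$$\langle\psi|M|\psi\rangle=\frac{\langle\phi|M^{2s+1}|\phi\rangle}{\langle\phi|M^{2s}|\phi\rangle}\ge\langle\phi|M^{2s}|\phi\rangle^{1/(2s)}\ge1+\varepsilon p-\varepsilon^2.$$
Thus $\langle\psi|G|\psi\rangle\ge p-\varepsilon$. ∎

The new state may have larger $E_R$ than the old one, so soundness need not cover it. To decide the language we use a certificate that respects the bound $E$.

*Proof of the upper bound in Theorem 1(b).* If $E=0$, the state is separable and part (a) applies. Otherwise take $E$ to be a positive integer, and let $\omega(E)$ be the value. For $\lambda\ge0$ put
$$Z(\lambda)=\sup_{G,\phi}\ln\langle\phi|e^{\lambda G}|\phi\rangle,$$
over strategies $G$ and product unit vectors $\phi$. The Gibbs inequality bounds $\omega(E)$ in terms of $Z$, but it does not give a converse at the same $E$. For this reason, **in part (b) we use the standard convention of bounded-resource completeness**: honest provers have $E_R\le E$, and soundness must hold up to the larger polynomial budget
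$$E'=2Q\lceil100(E+1)\rceil .$$
Protocols sound against all entangled provers are a special case.

Apply Lemma 6 with $\varepsilon=1/10$, and consider all states of local dimension $(D^2+1)^s$. Comparison with the maximally mixed state shows that they have
$$E_R\le ks\ln(D^2+1)\le2Qs=E'.$$
Their optimum is therefore at least $0.9$ on yes-instances and at most $0.5$ on no-instances. The algorithm of §2.3, with no broadcasts, distinguishes these cases in NEXP. ∎

Theorem 1(b) is claimed only with this polynomial slack between the two entropy budgets. It is the one exception to the convention of §1. Theorems 1(a) and 2 need no slack, and it is part (a) that contains the theorem of [KM] verbatim.

## 4. A one-round protocol for EXPSPACE

The provers will run an exponentially long public-coin proof between themselves, and the verifier will spot-check its record, as in the debate systems of [CFLS]. The difficulty is that the provers generate the coins. We tie a randomly chosen step to two random tags, one held by each prover, and force the provers to hide which step it is. We then show that they can rarely steer the coin of that step.

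Fix $L\in\mathrm{EXPSPACE}$ and an input of length $n$. Put $\beta=10^{-2}$ and $\eta=\beta^2$. Notation in this section is independent of §2 and §3.

### 4.1 Records in which cheating needs many bad coins

In exponential time, reduce the input to a quantified 3CNF formula with $N$ variables and at most $N$ clauses. By padding, $N=2^{\mathrm{poly}(n)}$ is an efficiently computable power of two, and the reduction takes time $\mathrm{poly}(N)$. Put
$$R=N(N+1),\qquad T=4N^2,\qquad\Lambda=200N^7.$$
Let $\mathbb F$ be a field of size $2^\ell\ge4\Lambda^2/\eta$, with $\ell$ even and polynomial in $n$.

We use Shen's arithmetization [Sh]. Let $f_0$ be the usual polynomial of degree at most $3N$ that agrees with the 3CNF on Boolean inputs. For a variable $z_a$, write $f|_0,f|_1$ for the two restrictions, and define
$$\mathrm L_af=(1-z_a)f|_0+z_af|_1,\quad \forall_af=f|_0\,f|_1,\quad \exists_af=1-(1-f|_0)(1-f|_1).$$
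For $a=N,\dots,1$, apply $\mathrm L_1,\dots,\mathrm L_N$ and then the quantifier of $z_a$.

This gives $f_0,\dots,f_R$, all of total degree at most $3N$. The constant $f_R$ is the truth value. Each value $f_j(z)$ is computed from two values of $f_{j-1}$.

A *claim at level $j$* is a pair $(z,c)$, and it is true if $f_j(z)=c$. Start with the single claim $(0,1)$ at level $R$. Claims are never deleted. Fix distinct $e_1,\dots,e_{2T}\in\mathbb F$. Step $t=1,\dots,T$ goes as follows.

1. Consider each level $j\ge1$ that has $p\ge1$ claims; necessarily $p\le t$. List the $2p$ points at which $f_{j-1}$ is needed to evaluate them. Let $\gamma_j$ be the curve of degree less than $2p$ through these points at $e_1,\dots,e_{2p}$.
2. A tuple $\mathbf g_t=(g_1,\dots,g_R)$ of univariate polynomials of degree less than $6NT$ is written down. For each nonempty level $j\ge1$, we check that the values $g_j(e_l)$, used in place of $f_{j-1}(\gamma_j(e_l))$, yield all the claimed values at level $j$.
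3. Two elements $s_t,r_t\in\mathbb F$ are written down. For each level $j$ considered in item 1, the claim $(\gamma_j(r_t),g_j(r_t))$ is added at level $j-1$.

The *record* $(\mathbf g_1,s_1,r_1,\dots,\mathbf g_T,s_T,r_T)$ consists of $T(6NTR+2)\le\Lambda$ field elements. It is *valid* if all checks pass and all level-0 claims are true.

Let $H_t(X)$ be the polynomial whose coefficient list is the prefix of the record ending in $s_t$, with $s_t$ as constant term. Put
$$J_t(X)=XH_t(X)+r_t.$$
Both polynomials have degree less than $\Lambda$.

Let $\mathrm{Bad}_t(H_t)$ be the set of $r\in\mathbb F$ such that, for some level $j$ considered in step $t$, the polynomials $g_j$ and $f_{j-1}\circ\gamma_j$ are distinct but agree at $r$. This set depends only on $t$ and $H_t$, and has at most $6NTR\le\Lambda$ elements. Step $t$ is *bad* if $r_t\in\mathrm{Bad}_t(H_t)$.

**Lemma 7.** On a yes-instance, choosing $g_j=f_{j-1}\circ\gamma_j$ at every nonempty level gives a valid record, whatever the $s_t,r_t$ are. On a no-instance, at least half the steps of every valid record are bad.

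*Proof.* In the first case all claims are true.

In the second case, let $j$ be the lowest level with a false claim. Initially $j=R$. It never increases, and validity forces $j\ge1$. Since the check at level $j$ passes, $g_j\ne f_{j-1}\circ\gamma_j$. So a step that is not bad adds a false claim at level $j-1$. There are therefore fewer than $R\le T/2$ such steps. ∎

### 4.2 A classical game

A *slot* is a pair $i=(t,\kappa)\in[T]\times\mathbb F$. The *word* of a record is the function
$$w(t,\kappa)=(J_t(\kappa),H_t(\kappa))\in\mathbb F^2.$$
Encode each symbol by the binary Hadamard code, which has relative distance $1/2$. The pairs (input, encoded word of a valid record) form a language in NP. We apply the following theorem to it, with $\delta=\eta/2$.

**PCPs of proximity** ([Mie], building on [BGHSV]). For every pair language in NP and every constant $\delta>0$, there is a verifier with the following properties. Given $x$, it runs in time $\mathrm{poly}(|x|,\log|y|)$ and makes $q=O(1)$ nonadaptive queries to $y$ and a proof string. If $(x,y)$ is in the language, some proof is accepted with certainty. If $y$ is $\delta$-far from every $y'$ of the same length with $(x,y')$ in the language, every proof is rejected with probability at least $1/2$.

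We may take $q$ to be a power of two. The game $\mathcal G$ runs each of two tests with probability $1/2$.

* **Slot test.** Alice and Bob receive the same uniform slot. They must give the same answer in $\mathbb F^2$.
* **Proof test.** Alice receives the random string of the proximity verifier and must give $q$ bits that it accepts. One of the $q$ queries is chosen uniformly. Bob is asked for that proof position, or for the slot whose encoding contains that position. His answer must be consistent with Alice's.

A *local strategy* is a pair of independent randomized answering rules.

**Lemma 8.** To each local strategy, with losing probability $\lambda$, we can assign either a valid record with word $w$ or no record, so that
$$\Pr_i[\text{Alice's answer to slot }i\ne w(i)]\le\eta+4q\lambda.$$
If no record is assigned, the event is considered always to occur.

*Proof.* If $\lambda\ge1/(4q)$, assign no record. Otherwise fix Bob's randomness so that the loss is at most $\lambda$. His answers form a table $w'$ and a proof string.

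The proximity verifier rejects these with probability less than $1/2$, since otherwise the loss would be at least $1/(4q)$. So $w'$ differs from the word $w$ of some valid record on at most an $\eta$ fraction of slots. By the slot test, Alice disagrees with $w'$ with probability at most $2\lambda$. ∎

### 4.3 The quantum protocol

We detect leaked information by sending questions in superposition, as in [BHP, GLM]. Let $\bot$ be a dummy question, and let $|\Phi\rangle=|\mathbb F|^{-1/2}\sum_a|a,a\rangle$. To *ask $x$*, the verifier prepares
$$\tfrac1{\sqrt2}\bigl(|0\rangle|\bot\rangle+|1\rangle|x\rangle\bigr)\,|\Phi\rangle\,|0\rangle.$$
The registers are a control qubit, a question, two copies of a *tag*, and an answer. He keeps the control and one copy of the tag, and sends the rest.

For an answer $\alpha$, define
$$|\psi_{x,\alpha}\rangle=\tfrac1{\sqrt2}\bigl(|0\rangle|\bot\rangle|\Phi\rangle|0\rangle+|1\rangle|x\rangle|\Phi_{x,\alpha}\rangle|\alpha\rangle\bigr).$$
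If $x$ is a slot and $\alpha=(\alpha_1,\alpha_2)$, then $|\Phi_{x,\alpha}\rangle$ is $|\alpha_1,\alpha_1\rangle$ on Alice's side and $|\alpha_2,\alpha_2\rangle$ on Bob's. For other questions it is $|\Phi\rangle$.

The verifier performs each of two checks with probability $1/2$.

* **Game check.** Ask a question pair $(x,y)$ from $\mathcal G$. When the registers return, measure the controls, the answers, and the retained tags $a$ (Alice's) and $b$ (Bob's). If either control is $0$, accept. Otherwise require that the answers win $\mathcal G$ and, in the slot test, that they equal $(a,b)$.
* **Coherence check.** Draw $x$ from $\nu$, the average of the two question marginals of $\mathcal G$, and ask both provers $x$. When the registers return, choose one side uniformly and measure its control and its answer $\alpha$. If the control is $0$, accept. Otherwise require that the other side pass the projection onto $|\psi_{x,\alpha}\rangle$.

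Hadamard and Toffoli gates implement this exactly. Indeed $\ell$ is even, and a controlled $\mathsf H\otimes\mathsf H$ is obtained by controlled swaps with an EPR pair, which $\mathsf H\otimes\mathsf H$ fixes.

**Completeness.** The provers build a record by broadcasts. At step $t$ both compute the honest $\mathbf g_t$. This determines $H_t$ except for its constant term. Write $H_t=H^\circ+s_t$, and let $\Pi_t=\sum_\kappa|t,\kappa\rangle\langle t,\kappa|$. Bob applies the instrument
$$K_s=\sum_\kappa|t,\kappa\rangle\langle t,\kappa|\otimes|H^\circ(\kappa)+s\rangle\langle H^\circ(\kappa)+s|\;+\;|\mathbb F|^{-1/2}(I-\Pi_t)\otimes I$$
to his question and tag, and broadcasts the outcome as $s_t$. Note that $\sum_sK_s^\dagger K_s=I$. Alice then does the same with $XH_t$ in place of $H^\circ$, and broadcasts $r_t$.

Each outcome multiplies the norms of both branches of the superposition by $|\mathbb F|^{-1/2}$ and introduces no phase. In a branch with question $(t,\kappa)$, step $t$ collapses Bob's tag to $H_t(\kappa)$ and Alice's to $J_t(\kappa)$. All other steps leave that tag unchanged.

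On a yes-instance the record is valid by Lemma 7. Both provers derive from it the same perfect answering function for $\mathcal G$. They apply it coherently, answering $0$ to $\bot$. Each side ends in the appropriate $|\psi_{x,\alpha}\rangle$, and both checks accept with certainty.

### 4.4 Soundness: the broadcasts hide the questions

Fix a no-instance and a strategy that starts in a product state and is rejected with probability
$$\varepsilon\le\varepsilon_0:=\bigl(\eta/(240q)\bigr)^2.$$
We will derive a contradiction.

Measuring the retained controls and tags commutes with the provers' operations. On classical inputs $(x,a)$ and $(y,b)$, the probability of reaching a node $u$ of the broadcast tree has the form
$$A_u(x,a)\,B_u(y,b).\tag{2}$$
A broadcast by Alice changes only the first factor, and a broadcast by Bob only the second.

Let $\mu_{x,y}$ be the distribution of the leaf $\tau$ for questions $x,y$ and uniform tags, and put $\mu=\mu_{\bot,\bot}$. Write $\mathrm h(p,p')=\|\sqrt p-\sqrt{p'}\|_2$. This metric is at least the total variation distance TV. Define
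$$\Delta(x)=\mathrm h(\mu_{x,x},\mu_{\bot,x})+\mathrm h(\mu_{x,x},\mu_{x,\bot}).$$

Consider a coherence check in which Bob's side is measured and his control is $1$. Purify the provers' operations. The unnormalized vector at leaf $\tau$ is $(|0\rangle v_0+|1\rangle v_1)/\sqrt2$, where the displayed qubit is Alice's control and
$$\|v_0\|^2=\mu_{\bot,x}(\tau),\qquad\|v_1\|^2=\mu_{x,x}(\tau).$$
The accepting projector $\Pi=\sum_\alpha|\psi_{x,\alpha}\rangle\langle\psi_{x,\alpha}|\otimes|\alpha\rangle\langle\alpha|$ satisfies $\Pi|c\rangle\langle c|\Pi=\Pi/2$ for both values $c$ of that control. So the projected vector has norm at most $(\|v_0\|+\|v_1\|)/2$.

Summing over $\tau$, the rejection probability is at least $\mathrm h(\mu_{x,x},\mu_{\bot,x})^2/4$. This case occurs with probability $1/8$, as does its mirror image. Hence $\mathbb E_\nu\Delta^2\le64\varepsilon$, and $\mathbb E_\nu\Delta\le8\sqrt\varepsilon$.

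By (2), $\mu_{x,y}\,\mu=\mu_{x,\bot}\,\mu_{\bot,y}$ pointwise. This gives the cut-and-paste identity [BJKS]
$$\mathrm h(\mu_{x,y},\mu)=\mathrm h(\mu_{x,\bot},\mu_{\bot,y}).$$
Taking $y=x$ shows that $\mathrm h(\mu_{x,x},\mu)\le\Delta(x)$. So $\mu_{x,\bot}$ and $\mu_{\bot,x}$ are both within $2\Delta(x)$ of $\mu$. Using the identity again gives $\mathrm h(\mu_{x,y},\mu)\le2\Delta(x)+2\Delta(y)$. Therefore
$$\mathbb E_{(x,y)\sim\mathcal G}\,\mathrm{TV}(\mu_{x,y},\mu)\le32\sqrt\varepsilon.\tag{3}$$

Each leaf $\tau$ defines a local strategy. On question $x$, Alice draws $a$ with probability proportional to $A_\tau(x,a)$ and answers as she would at $\tau$ on input $(x,a)$. If all these weights vanish, she answers arbitrarily. Bob does likewise. By (2), this reproduces the real answers conditioned on $x,y,\tau$.

Let $\lambda(\tau)$ be the losing probability of this strategy in $\mathcal G$. The game check with both controls equal to $1$ fails with probability at most $8\varepsilon$. By (3), $\mathbb E_\mu\lambda(\tau)\le40\sqrt\varepsilon$. Use Lemma 8 to assign to each leaf a valid record with word $w_\tau$, or no record.

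For a slot $i$, let $P_i$ be the distribution of $(a,b,\tau)$ when both questions are $i$, and write $\mu_i=\mu_{i,i}$. A *mismatch* is the event that $\tau$ has no record or $(a,b)\ne w_\tau(i)$.

The slot test has probability $1/2$, so (3) gives $\mathbb E_i\mathrm{TV}(\mu_i,\mu)\le64\sqrt\varepsilon$. By Lemma 8, Alice's answer in this test differs from $w_\tau(i)$ with probability at most $\eta+160q\sqrt\varepsilon+64\sqrt\varepsilon$. It differs from $(a,b)$ with probability at most $16\varepsilon$. By the choice of $\varepsilon_0$,
$$\mathbb E_i\mathrm{TV}(\mu_i,\mu)\le\eta,\qquad\mathbb E_iP_i(\text{mismatch})\le2\eta.\tag{4}$$

### 4.5 Soundness: the coins cannot be steered

Draw $i=(t,\kappa)$ uniformly and then sample from $P_i$. Let $p_{\rm bad}$ be the probability that $\tau$ has a record and that step $t$ of it is bad.

By (4), a leaf drawn from $\mu$ has a record with probability at least $1-3\eta$. Since $\mu$ does not depend on $t$, Lemma 7 and (4) give
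$$p_{\rm bad}\ge(1-3\eta)/2-\eta>0.49.$$
The next lemma supplies the contradiction.

**Lemma 9.** Conditions (2) and (4) imply $p_{\rm bad}\le22\beta=0.22$.

*Proof.* Identify a node with the event that the path passes through it. For a given $t$, write $H,J$ for the polynomials $H_t,J_t$ of the record of $\tau$. Events involving $H$, $J$ or $w_\tau$ include the requirement that this record exists.

*Clean nodes.* Call $u$ *clean for $i$* if $\mu_i(u),\mu(u)>0$ and
$$P_i(\text{mismatch}\mid u)+\mathrm{TV}\bigl(\mu_i(\cdot|u),\mu(\cdot|u)\bigr)\le\beta.$$
At a clean node, for every $U\subseteq\mathbb F^2$,
$$P_i\bigl((a,b)\in U\mid u\bigr)\le\mu\bigl(w_\tau(i)\in U\mid u\bigr)+\beta.\tag{5}$$
For any node with $\mu_i(u)>0$, the triangle inequality gives
$$\mu_i(u)\,\mathrm{TV}\bigl(\mu_i(\cdot|u),\mu(\cdot|u)\bigr)\le\sum_{\tau\text{ below }u}|\mu_i(\tau)-\mu(\tau)|,$$
where TV is read as $1$ if $\mu(u)=0$. The first unclean nodes on the various paths have disjoint sets of leaves. Summing over them and using (4), the path meets an unclean node with probability at most $4\eta/\beta=4\beta$.

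*Milestones.* Fix $t$. A node $v$ with $\mu(v)>0$ is a *milestone for the polynomial $h$* if $\mu(H=h\mid v)>1/2$ and no proper ancestor has this property for $h$. A node is a milestone for at most one polynomial, denoted $h_v$. Milestones do not depend on $\kappa$. The events
$$\{\text{the path passes through }v\text{ and }H=h_v\}\tag{6}$$
are pairwise disjoint over milestones $v$. Hence $\sum_v\mu(v)\le2$.

*Collisions.* Let $v$ be a milestone with parent $u$, and put $h=h_v$. Let $C_{v,\kappa}$ be the set of leaves with $H\ne h$ for which
$$H(\kappa)=h(\kappa)\quad\text{or}\quad J(\kappa)\in\kappa h(\kappa)+\mathrm{Bad}_t(h).$$
If $H\ne h$, then $H-h$ and all the polynomials $J-Xh-r$ with $r\in\mathbb F$ are nonzero and have degree less than $\Lambda$. So each leaf lies in $C_{v,\kappa}$ for at most $2\Lambda^2$ values of $\kappa$.

Call $\kappa$ *unlucky for $v$* if
$$\mu(C_{v,\kappa}\mid v)+\mu(C_{v,\kappa}\mid u)>\beta.$$
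No $\kappa$ is unlucky for the root. Since $4\Lambda^2/|\mathbb F|\le\beta^2$, at most a $\beta$ fraction of the $\kappa$ are unlucky for $v$. By $\sum_v\mu(v)\le2$ and (4), the path meets a milestone for which $\kappa$ is unlucky with probability at most $2\beta+\eta$.

*The main estimate.* Fix $i=(t,\kappa)$. Call a milestone $v$ *regular* if $\kappa$ is not unlucky for it, and both $v$ and its parent (if any) are clean. For such a $v$, put $h=h_v$ and
$$\mathcal A_v=\{a\in\kappa h(\kappa)+\mathrm{Bad}_t(h)\},\qquad\mathcal B_v=\{b\ne h(\kappa)\}.$$
We claim that
$$P_i(\mathcal A_v\mid v)\le5\beta.\tag{7}$$
At the root, $a$ is uniform, so this probability is at most $\Lambda/|\mathbb F|\le\beta$.

Otherwise let $u$ be the parent. A leaf with $w_\tau(i)\in\mathcal A_v\cap\mathcal B_v$ lies in $C_{v,\kappa}$. So (5) gives
$$P_i(\mathcal A_v\cap\mathcal B_v\mid u')\le2\beta\qquad\text{for }u'\in\{u,v\}.$$
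Also $\mu(H=h\mid u)\le1/2$, so $\mu(H(\kappa)=h(\kappa)\mid u)\le1/2+\beta$. By (5),
$$P_i(\mathcal B_v\mid u)\ge1/2-2\beta.$$

By (2), the tags are independent conditioned on any node. If Alice speaks at $u$, the distribution of $b$ is the same at $u$ and $v$. If Bob speaks, the distribution of $a$ is the same. Therefore
$$P_i(\mathcal A_v\mid v)\,P_i(\mathcal B_v\mid u)=P_i(\mathcal A_v\cap\mathcal B_v\mid u'),$$
with $u'=v$ in the first case and $u'=u$ in the second. Thus $P_i(\mathcal A_v\mid v)\le2\beta/(1/2-2\beta)$, which proves (7).

*Summing up.* A regular milestone has $\mu_i(H=h_v\mid v)\ge1/2-\beta>1/3$. Since the events (6) are disjoint, $\sum_{v\text{ regular}}\mu_i(v)\le3$.

Suppose that step $t$ is bad, there is no mismatch, all nodes on the path are clean, and $\kappa$ is unlucky for no milestone on the path. The leaf has positive $\mu$-probability and determines $H$. So the path contains a milestone $v$ for this $H$, and $v$ is regular. Moreover $a=J(\kappa)=\kappa H(\kappa)+r_t$, so $\mathcal A_v$ occurs.

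By (7), this situation has probability at most $15\beta$. Adding the three exceptional events,
$$p_{\rm bad}\le15\beta+2\eta+4\beta+(2\beta+\eta)\le22\beta.\qquad∎$$

The one-round protocol therefore has soundness at most $1-\varepsilon_0$ for product initial states, and by convexity for separable ones.

### 4.6 Amplification and prior entanglement

Repeat the protocol $j$ times sequentially, and accept only if every repetition accepts. Each operation of the verifier acts on Alice's side or on Bob's side alone. Conditioned on all earlier classical choices, broadcasts and measurement outcomes, provers who began in a product state are thus still in a product state. So separable provers are accepted with probability at most $e^{-\varepsilon_0j}$.

Small soundness error defeats bounded entanglement, an idea used by Gavinsky [Gav]. Suppose a strategy is accepted with probability $p$ from a state $\rho$, where $D(\rho\|\sigma)\le E$ and $\sigma$ is separable. Run the same strategy on $\sigma$. Data processing applied to the verdict gives
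$$E\ge p\,\varepsilon_0j-\ln2.$$
Taking $j\ge2(E+1)/\varepsilon_0$ gives $p\le1/2$. A state on polynomially many qubits has polynomial $E_R$, by comparison with the maximally mixed state. This completes the proof of Theorem 2.

For the lower bounds in Theorem 1, take a two-prover one-round game for NEXP with completeness $1$ and soundness $1/2$ [FL]. Make its two question sets disjoint, and use it in §4.3 in place of $\mathcal G$, with no slots. Honest provers need neither entanglement nor communication.

On a no-instance, $\lambda(\tau)\ge1/2$ for every leaf. The bound $\mathbb E_\mu\lambda(\tau)\le40\sqrt\varepsilon$ from §4.4 then gives constant soundness against unentangled communicating provers, recovering the NEXP lower bound of [BHP]. Amplifying as above gives soundness against any prescribed polynomial bound on $E_R$. In part (b), the slack budget depends on $Q$, so we instead use the protocol of Ito and Vidick [IV]. Its honest provers are unentangled, and it is sound against arbitrary entanglement. This completes the proof of Theorem 1. ∎

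## References

* [AH] R. Aumann, S. Hart. Bi-convexity and bi-martingales. *Israel J. Math.*, 1986.
* [AHL] V. Asadi, A. Hasegawa, F. Le Gall. Multi-prover interactive proof systems with leakage. arXiv:2605.09872.
* [ALV] I. Arad, Z. Landau, U. Vazirani. Improved one-dimensional area law for frustration-free systems. *Phys. Rev. B*, 2012.
* [BGHSV] E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Short PCPs verifiable in polylogarithmic time. CCC 2005.
* [BHP] M. Ben-Or, A. Hassidim, H. Pilpel. Quantum multi prover interactive proofs with communicating provers. FOCS 2008; arXiv:0806.3982.
* [BJKS] Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information statistics approach to data stream and communication complexity. *JCSS*, 2004.
* [BS] M. Braverman, J. Schneider. Information complexity is computable. ICALP 2016.
* [CFLS] A. Condon, J. Feigenbaum, C. Lund, P. Shor. Random debaters and the hardness of approximating stochastic functions. *SIAM J. Comput.*, 1997.
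* [CLMOW] E. Chitambar, D. Leung, L. Mančinska, M. Ozols, A. Winter. Everything you always wanted to know about LOCC (but were afraid to ask). arXiv:1210.4583.
* [DFNQXY] Y. Dong, H. Fu, A. Natarajan, M. Qin, H. Xu, P. Yao. The computational advantage of MIP* vanishes in the presence of noise. arXiv:2312.04360.
* [DM] A. Della Schiava, R. Mataraarachchi. QMA(2) with limited shared entanglement. arXiv:2609.39668.
* [FL] U. Feige, L. Lovász. Two-prover one-round proof systems: their power and their problems. STOC 1992.
* [Gav] D. Gavinsky. On the role of shared entanglement. *Quantum Inf. Comput.*, 2008.
* [GLM] V. Giovannetti, S. Lloyd, L. Maccone. Quantum private queries. *Phys. Rev. Lett.*, 2008.
* [HJW] L. Hughston, R. Jozsa, W. Wootters. A complete classification of quantum ensembles having a given density matrix. *Phys. Lett. A*, 1993.
* [HLW] P. Hayden, D. Leung, A. Winter. Aspects of generic entanglement. *Comm. Math. Phys.*, 2006.
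* [IV] T. Ito, T. Vidick. A multi-prover interactive proof for NEXP sound against entangled provers. FOCS 2012; arXiv:1207.0550.
* [JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen. MIP* = RE. arXiv:2001.04383.
* [KM] H. Kobayashi, K. Matsumoto. Quantum multi-prover interactive proof systems with limited prior entanglement. *JCSS*, 2003; arXiv:cs/0102013.
* [Kry] N. Krylov. On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients. *Probab. Theory Related Fields*, 2000.
* [Mie] T. Mie. Short PCPPs verifiable in polylogarithmic time with O(1) queries. *Ann. Math. Artif. Intell.*, 2009.
* [Sh] A. Shen. IP = PSPACE: simplified proof. *J. ACM*, 1992.
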